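\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\nn}{\mathfrak{n}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Solvability and flows]{Solvability and flows in the closure of groups of analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every small member of an analytic deformation of the trivial action on a compact manifold either is solvable or has non-commuting local flows in its closure on an open set of full measure. The dimension is arbitrary, and no fixed point or contraction is assumed. The result follows from a quantitative local theorem. The latter also shows that, for birational maps of any degree, the hypothesis of Ghys's recurrence theorem already implies the existence of flows.
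\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct vector fields in the closure of non-solvable groups of analytic diffeomorphisms in every dimension. Such vector fields are the basis of the Shcherbakov--Nakai theory in dimension one. We state the results first and then compare them with earlier work.

Let $G$ be a group or a pseudogroup of real analytic diffeomorphisms in dimension $n$. Holomorphic maps are included by forgetting the complex structure. We call $p$ a \emph{flow point} of $G$ if there are analytic vector fields $X,Y$ near $p$, with $[X,Y](p)\neq0$, whose local flows are limits of elements of $G$; see Definition~\ref{defflow}. Flow points form an open set. A flow point is recurrent, and the closure of its orbit contains an analytic arc. Throughout the paper we set
$$d=n\binom{n+40}{n},\qquad \kappa=\frac1{300}.$$
No attempt has been made to optimize these numbers.

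An \emph{analytic family of actions} of a group $\Gamma$ on a manifold $M$ is a family of homomorphisms $\rho_s:\Gamma\to{\rm Diff}^\omega(M)$, with $s$ in a neighborhood of $0\in\R^q$, such that $(s,x)\mapsto\rho_s(\gamma)(x)$ is analytic for every $\gamma$.

\medskip
\noindent{\bf Theorem A.} {\sl Let $(\rho_s)$ be an analytic family of actions of a group $\Gamma$ on a connected real analytic $n$-manifold $M$. Let $N=\ker\rho_0$ and let $K\subset M$ be compact. There are a neighborhood $P$ of $0$ and an analytic subset $Z\subset P$ such that:
\begin{enumerate}
\item for $s\in Z$, the group $\rho_s(N)$ is solvable of derived length at most $d$;
\item for $s\in P\setminus Z$, the group $\rho_s(N)$ is not solvable, and almost every point of $K$ is a flow point of it.
\end{enumerate}}

\medskip
\noindent{\bf Remark.} The main case is $N=\Gamma$, that is, a deformation of the trivial action. More generally, if $\rho_0(\Gamma)$ is virtually solvable, then every nearby group $\rho_s(\Gamma)$ either is virtually solvable or has flows in its closure. The alternative holds for \emph{every} small parameter, with no genericity or arithmetic condition.

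\medskip
Theorem A is deduced from a local statement whose constants depend only on $n$. Let $\Delta_r\subset\C^n$ be the polydisc of radius $r$, let $I_r=\Delta_r\cap\R^n$, and let $\|\cdot\|_r$ be the sup norm on $\Delta_r$. A holomorphic map or vector field is \emph{real} if it is real on real points. The \emph{size} of a map $f$ on $\Delta_r$ is $\|f-\id\|_r$, and the size of a finite family is the largest size of its members. Put $w_0(x)=x$, and let $w_{k+1}$ be the commutator of two copies of $w_k$ in disjoint letters. The values of $w_k$ on a group $G$ generate its $k$-th derived group $D^kG$. A \emph{tuple} will always have $2^d$ entries.

\medskip
\noindent{\bf Theorem B.} {\sl There is $\epsilon=\epsilon(n)>0$ with the following property. Let $f$ be a tuple of real maps of size at most $\delta$ on $\Delta_1$, where $0<\delta\le\epsilon$. Suppose that
$$\|w_d(f)-\id\|_{1/2}\ \ge\ \exp(-\delta^{-\kappa}).$$
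Then every point of $I_{1/2}$ outside a relatively closed pluripolar set, and so almost every point, is a flow point of the pseudogroup generated by $f$. Moreover, for every $k$, some word in the $k$-th derived group of the free group defines a non-trivial element of this pseudogroup on $\Delta_{1/2}$.}

\medskip
In other words, maps close to the identity generate flows unless they satisfy a solvability law up to an exponentially small error.

For birational maps this error can be removed. Following Ghys \cite{Gh}, given a finite set $S=S(0)$, let $S(j+1)$ consist of the commutators $[g^{\pm1},h^{\pm1}]$ with $g\in S(j)$ and $h\in S(j)\cup S(j-1)$, where $S(-1)=\emptyset$. The set $S$ is \emph{pseudo-solvable} if $S(j)=\{\id\}$ for some $j$.

\medskip
\noindent{\bf Theorem C.} {\sl There is $\epsilon=\epsilon(n)>0$ with the following property. Let $S$ be a finite set of real birational maps, of arbitrary degrees, which are holomorphic and of size at most $\epsilon$ on $\Delta_1$. Then either $S$ is pseudo-solvable, or almost every point of $I_{1/4}$ is a flow point of the pseudogroup generated by $S$.}

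\medskip
\noindent{\bf Remark.} We do not know whether Theorem C holds for all analytic maps. For those, we only prove that in a counterexample the sizes of the sets $S(j)$ would have to decay like the reciprocal of a tower of exponentials; see (\ref{tower}).

\medskip
Let us place these statements in context. In a Lie group, Zassenhaus's lemma and Cartan's closed subgroup theorem show that a subgroup generated near the identity either is nilpotent or has one-parameter groups in its closure. See \cite{BG} for the density of such subgroups in perfect Lie groups. For non-solvable subgroups of ${\rm Diff}(\C,0)$, flows in the closure go back to Shcherbakov \cite{Sh} and Nakai \cite{Na}. For analytic circle diffeomorphisms close to the identity they were obtained by Rebelo \cite{Re}. The constructions known to us in higher dimension rely on the linear parts at a fixed point. Loray and Rebelo \cite{LR} use a contraction, as does the recent work \cite{QS} on H\'enon maps, and Belliart \cite{Be} assumes that the group of linear parts is large.

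Without such assumptions, the available conclusion was recurrence. Ghys \cite{Gh} proved it for groups that are generated near the identity and are not pseudo-solvable. Rebelo and Reis \cite{RR} proved it for non-solvable groups of germs of $(\C^2,0)$ tangent to the identity, by showing that pseudo-solvable groups of such germs are solvable. Rib\'on \cite{Ri} extended their recurrence theorems to every dimension. Ghys's criterion also gives the local non-discreteness found by Rebelo and Roeder for automorphisms of cubic surfaces; see \cite{RRo}.

The paper \cite{RR} is our starting point, and it leaves two problems open. The first is whether flows exist in higher dimension with no hypothesis beyond non-solvability, which its authors considered rather unlikely. The second, suggested by the Stokes maps of differential Galois theory, is to treat pseudogroups that do not fix a point. Theorem B addresses both: it gives flows for non-solvable groups tangent to the identity, and for their small perturbations (Corollary~\ref{germs}).

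We finish with an outline. Iterated commutators provide elements $\id+\delta X$ with $\delta\to0$. The difficulty is that the normalized fields $X$ may concentrate at the boundary of the domain and have no non-zero limit. We avoid this by working with finite families of fields in which each member is nearly a combination of brackets of members. As in the Solovay--Kitaev algorithm \cite{DN}, commutators reproduce such a family at a smaller scale. In infinite dimension the errors grow in this process. The main new point is that the Jacobi identity allows the errors to be absorbed into the family, which gives a quadratically convergent scheme. A first family is found by counting dimensions in a space of jets, so no classification of Lie algebras is needed.

Section 2 contains the basic estimates and the statements of two technical theorems. Theorems A, B and C are deduced from them in Section 3, and Section 4 gives some consequences. The scheme is constructed in Section 5. The technical theorems are proved in Sections 6 and 7.

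\section{Basic notions}

\subsection{Pseudogroups and their closures}

We use the max norm on $\C^n$. A word in local maps is defined at a point if all the intermediate images lie in the relevant domains. The inverse of a map close to the identity is its inverse branch close to the identity.

\begin{defi}\label{defflow}
A germ $X$ of real analytic vector field at $p$ is \emph{in the closure} of $G$ if there is a complex neighborhood $V$ of $p$ with the following property. For every small real $\tau$, the map $\exp(\tau X)$ is a uniform limit on $V$ of holomorphic maps whose restrictions to the real points of $V$ belong to $G$. The point $p$ is a \emph{flow point} if there are two such germs with $[X,Y](p)\ne0$.
\end{defi}

Our sign convention is $[X,Y]=DX\cdot Y-DY\cdot X$, which matches $[f,g]=fgf^{-1}g^{-1}$. A \emph{monomial} is an iterated bracket of letters, and its degree is the number of occurrences of letters. It can be evaluated on vector fields, and also on maps by reading brackets as commutators. A \emph{Lie polynomial} is a real linear combination of monomials. Its \emph{weight} is the sum of the absolute values of the coefficients.

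\subsection{Some estimates}

The following standard facts will be used repeatedly.

\smallskip
\noindent(E1) By Cauchy's inequality, $\|[X,Y]\|_{r-\lambda}\le2\lambda^{-1}\|X\|_r\|Y\|_r$.

\smallskip
\noindent(E2) Let $f_i=\id+u_i$ be holomorphic, with $t=\sum_i\|u_i\|_r\le\lambda/10$. Then $f_1^{\pm1}\circ\dots\circ f_k^{\pm1}$ is defined on $\Delta_{r-\lambda}$. There it has size at most $t$, and it differs from $\id+\sum\pm u_i$ by at most $2t^2/\lambda$. Indeed, each $u_i$ is evaluated within distance $t$ of the initial point.

\smallskip
\noindent(E3) If $f_i=\id+\zeta X_i+O(\zeta^2)$ and $\mu$ is a monomial of degree $q$, then $\mu(f)=\id+\zeta^q\mu(X)+O(\zeta^{q+1})$.

\smallskip
\noindent(E4) (Two constants theorem \cite{Kl}.) Let $E\subset\Delta_r$ be non-pluripolar, for instance a subset of $I_r$ of positive measure, and let $r'<r$. There is $a>0$ such that $\|\varphi\|_{r'}\le(\sup_E|\varphi|)^a$ for every holomorphic $\varphi$ with $\|\varphi\|_r\le1$.

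\smallskip
\noindent(E5) A word $w$ in the $d$-th derived group of a free group is a product of values of $w_d$. Hence there is $C=C(w)$ with the following property. If $r'<r''<r$ and the family $g$ has sufficiently small size on $\Delta_r$, then some tuple $f$ of words in $g$ of length at most $C$ satisfies
$$\|w_d(f)-\id\|_{r''}\ge C^{-1}\|w(g)-\id\|_{r'}.$$

We also need Neishtadt's theorem \cite{Ne}, in the form proved by Gelfreich and Vieiro \cite{GV}.

\begin{lemma}\label{neish}
Let $r'<r$. There is $c>0$ such that, if $\delta$ is small and $f$ is a real map of size at most $\delta$ on $\Delta_r$, then some real vector field $X$ satisfies $\|X\|_{r'}\le2\delta$ and $\|f-\exp X\|_{r'}\le e^{-c/\delta}$.
\end{lemma}

The field is a partial sum of $\sum_{k\ge1}(-1)^{k+1}T^k(\id)/k$, where $T\varphi=\varphi\circ f-\varphi$. In particular it is real.

\subsection{Two technical theorems}

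The first one produces a flow point from a polynomial lower bound.

\begin{theorem}\label{pointwise}
For every $A>0$ there is $\epsilon(A,n)>0$ with the following property. If $f$ is a tuple of real maps of size at most $\delta$ on $\Delta_1$, where $0<\delta\le\epsilon(A,n)$, and if $|w_d(f)(0)|\ge\delta^A$, then $0$ is a flow point of the pseudogroup generated by $f$.
\end{theorem}

The second one turns an exponential lower bound into a polynomial one at a smaller scale.

\begin{theorem}\label{renorm}
There are $\epsilon,A>0$, depending only on $n$, with the following property. Let $0.9\le r\le1$, $0<\delta\le\epsilon$ and $\lambda=1/\log(1/\delta)$. Let $f$ be a tuple of real maps of size at most $\delta$ on $\Delta_r$ such that $\|w_d(f)-\id\|_{1/2}\ge\exp(-\delta^{-\kappa})$. Then there is a tuple $f'$ of words in $f$, taken in the first derived group and defined on $\Delta_{r-\lambda}$, whose sizes $\delta'$ on $\Delta_{r-\lambda}$ and $\theta'$ on $\Delta_{2/3}$ satisfy
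$$0<\theta'\le\delta'\le\delta^2,\qquad \|w_d(f')-\id\|_{1/2}\ \ge\ (\theta')^A\ \ge\ \exp(-(\delta')^{-\kappa}).$$
\end{theorem}

\section{Proof of Theorems A, B and C}

In this section we assume Theorems \ref{pointwise} and \ref{renorm}.

\begin{proof}[Proof of Theorem B]
Apply Theorem \ref{renorm} repeatedly. This is possible because the total loss of radius is at most $2/\log(1/\epsilon)\le0.1$. We obtain tuples $f^{(k)}$ of words in the $k$-th derived group. Their sizes $\theta_k>0$ on $\Delta_{2/3}$ tend to $0$, and
$$\|w_d(f^{(k)})-\id\|_{1/2}\ge\theta_k^A,\qquad\|w_d(f^{(k)})-\id\|_{3/4}\le1.$$
This proves the last assertion of the theorem.

Let $E$ be the relatively closed set of points of $I_{1/2}$ that are not flow points. Suppose that $E$ is not pluripolar. By (E4), there are $A'>0$ and points $x_k\in E$ which $w_d(f^{(k)})$ moves by at least $\theta_k^{A'}$. Rescale the polydisc of radius $1/6$ about $x_k$ to $\Delta_1$. For large $k$, Theorem \ref{pointwise} applies with $\delta=6\theta_k$ and exponent $2A'$. So $x_k$ is a flow point, a contradiction.
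\end{proof}

\begin{proof}[Proof of Theorem A]
Embed $M$ analytically in a Euclidean space, and restrict $s$ to a small closed cube centered at $0$. Let $Z_k$ be the set of $s$ for which $\rho_s(D^kN)$ is trivial. It is the common zero set of the maps $s\mapsto\rho_s(\gamma)(x)-x$. Here $\gamma$ runs over any generating set of $D^kN$ and, since $M$ is connected, $x$ runs over any non-empty open set. The ring of analytic functions on a compact cube is Noetherian \cite{Fr}, so finitely many of these equations suffice. Thus $Z_k$ is analytic, and $0\in Z_d\subset Z_{2d}$.

Given $p\in M$ and finitely many $\gamma\in N$, there is a chart centered at $p$ in which the maps $\rho_s(\gamma)(x)$ extend holomorphically to $x\in\Delta_2$ and small complex $s$. We always use charts of this kind.

\smallskip
\noindent{\it Claim. The sets $Z_d$ and $Z_{2d}$ coincide near $0$.}

Otherwise the curve selection lemma \cite{BM} gives an analytic arc with $s(0)=0$ and $s(t)\in Z_{2d}\setminus Z_d$ for $t>0$. Choose a tuple $\gamma$ in $N$ such that $f_t=\rho_{s(t)}(\gamma)$ does not satisfy $w_d(f_t)=\id$ identically in $t$. In a chart, $f_t$ has size $O(t)$ on $\Delta_1$. By analyticity, $\|w_d(f_t)-\id\|_{1/2}\ge t^A$ for some $A$ and all small $t>0$. By the last assertion of Theorem B, the group $\rho_{s(t)}(N)$ is not solvable. This contradiction proves the claim.

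\smallskip
Let $Z=Z_d$. Choose finitely many tuples $\gamma$ \emph{in $D^dN$} such that the conditions $\rho_s(w_d(\gamma))=\id$ define $Z_{2d}$. Take a chart at a point $p\in K$, and put $t={\rm dist}(s,Z)$. The tuples $\rho_s(\gamma)$ are trivial for $s\in Z$, so they have size $O(t)$ on $\Delta_1$.

On the other hand, by the claim, $Z$ is defined near $0$ by the conditions that the maps $\rho_s(w_d(\gamma))$ fix finitely many points of $I_{1/2}$. By the \L ojasiewicz inequality \cite{BM}, there is $A$ such that, for every small $s$, one of these maps has size at least $t^A$ on $\Delta_{1/2}$. Hence Theorem B applies in this chart for every small $s\notin Z$. Finitely many of the resulting cubes $I_{1/2}$ cover $K$.
\end{proof}

We turn to Theorem C. Theorem B will be used in the following form, which follows from (E5) by rescaling $\Delta_{3/4}$ to $\Delta_1$.

\begin{lemma}\label{words}
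Let $w$ be a word in the $d$-th derived group of a free group. Let $g$ be a family of real maps of size at most $\delta$ on $\Delta_{0.8}$, with $\delta>0$ small in terms of $w$ and $n$. If $\|w(g)-\id\|_{1/3}\ge\exp(-\delta^{-\kappa/2})$, then almost every point of $I_{3/8}$ is a flow point.\qed
\end{lemma}

We also use a theorem of Rib\'on \cite{Ri}. For a finite symmetric set $S$, put $S_p(0)=S$ and $S_p(j)=\{\id\}$ for $j<0$. Let $S_p(j+1)$ consist of the commutators $[g,h]$ and $[h,g]$ with $g\in S_p(j)$ and $h\in S_p(j-p)\cup\dots\cup S_p(j)$. The theorem gives $p=p(n)$ such that, \emph{if $S$ generates a subgroup of ${\rm Diff}(\C^{n+1},0)$ with unipotent linear parts and $S_p(j)=\{\id\}$ for some $j$, then this subgroup is solvable.}

Call a function of an integer $m$ \emph{elementary} if it is bounded by a fixed iterate of the exponential.

\begin{lemma}\label{effective}
There is an elementary function $E$ with the following property. Let $f$ be a tuple of real rational maps of degree at most $m$ and of size at most $1/E(m)$ on $\Delta_1$. If $w_d(f)\ne\id$, then almost every point of $I_{3/8}$ is a flow point.
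\end{lemma}

\begin{proof}
Let $S=\{f_i^{\pm1}\}$, $j_1=d(p+1)$ and $T=S_p(j_1)\cup\dots\cup S_p(j_1+p)$. As words, $T\subset D^d\langle S\rangle$ and $S_p(2j_1)\subset D^d\langle T\rangle$. Let $\alpha(f)$ be the size of $T\cup\{w_d(f)\}$ on $\Delta_{0.8}$. Let $\beta(f)$ be the size of $S_p(2j_1)$ on $\Delta_{1/3}$. The words involved depend only on $n$.

Let $\mathcal R(m,\epsilon)$ be the set of tuples of real rational maps of degree at most $m$ and of size at most $\epsilon$ on $\Delta_1$. Write each map as $P/Q$, where the scalar polynomial $Q$ has norm $1$. The condition becomes $|P-zQ|\le\epsilon|Q|$ on $\Delta_1$, which defines a compact semialgebraic set of coefficients. For $\epsilon$ small in terms of $n$, the functions $\alpha$ and $\beta$ are semialgebraic on this set. They are continuous by Montel's theorem.

We claim that, for every $m$ and all sufficiently small $\epsilon>0$,
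\begin{equation}\label{zeros}
\beta(f)=0\ \Longrightarrow\ \alpha(f)=0\qquad\text{on }\mathcal R(m,\epsilon).
\end{equation}
Otherwise curve selection gives an arc $f_t$, with coefficients analytic in $t$, such that $f_0=\id$, the size of $f_t$ tends to $0$, and $\beta(f_t)=0<\alpha(f_t)$ for $t>0$. Choose $x\in I_{1/3}$ at which the denominators do not vanish for $t=0$. The germs at $(x,0)$ of $(z,t)\mapsto(f_{i,t}(z),t)$ generate a group with unipotent linear parts. It is solvable by Rib\'on's theorem. As in the claim in the proof of Theorem A, Theorem B then shows that its $d$-th derived group is trivial. Thus $\alpha(f_t)=0$, a contradiction.

All the sets and functions above are defined by first order formulas over $\R$ whose length is polynomial in $m$. Quantifier elimination \cite{Co} replaces such a formula by polynomial inequalities whose degrees and integer coefficients are elementary in its length. In the rest of the proof, the $E_i$ are elementary integer-valued functions of $m$.

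The values of $\epsilon$ satisfying (\ref{zeros}) form an interval with left endpoint $0$. Its right endpoint is a non-zero root of one of the above polynomials. So (\ref{zeros}) holds for $\epsilon=1/E_1$. By compactness, the function
$$h(a)=\min\{\beta(f)\;;\ f\in\mathcal R(m,1/E_1),\ \alpha(f)\ge a\},\qquad a>0,$$
is positive where it is defined. Its graph lies on a curve $H(a,h)=0$, where $H$ is a non-zero integer polynomial whose degree and coefficients are bounded by $E_2$. Since $h>0$, we may assume that $H(a,0)\not\equiv0$. Then $|H(a,0)|\ge a^{E_2}/2$ for $a\le1/(4E_2)$. Comparing $H(a,0)$ with $H(a,h(a))=0$ gives $h(a)\ge a^{E_3}$ for $a\le1/E_3$.

Under the hypotheses of the lemma, $0<\alpha(f)=O(1/E(m))$. For a suitable elementary $E$ we therefore have
$$\beta(f)\ge\alpha(f)^{E_3}\ge\exp(-\alpha(f)^{-\kappa/2}).$$
Lemma \ref{words}, applied to the family $T$, completes the proof.
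\end{proof}

\begin{proof}[Proof of Theorem C]
By (E2), the commutator of two maps of size at most $\delta$ has size at most $32\delta^{3/2}$ after a loss $\delta^{1/2}$ of radius. Hence, as observed by Ghys, for small $\epsilon$ the sets $S(j)$ are defined on $\Delta_{0.9}$ and their sizes there tend to $0$.

Suppose that $S$ is not pseudo-solvable and that the conclusion about flow points fails. Let $\delta_j>0$ be the size of $\Sigma_j=S(j)\cup S(j+1)$ on $\Delta_{0.8}$. The elements of $\Sigma_{j+2d}$ are values on $\Sigma_j$ of a fixed finite list of words in a $d$-th derived group. By Lemma \ref{words} and (E4), for large $j$,
\begin{equation}\label{tower}
\delta_{j+2d}\le\exp(-\delta_j^{-\kappa/3}).
\end{equation}
So far we have not used that the maps are birational.

By (\ref{tower}), $1/\delta_j$ eventually exceeds any elementary function of $j$. Since $\Sigma_{j+2d}\neq\{\id\}$, (E5) gives a tuple $f$ of words of bounded length in $\Sigma_j$ with $w_d(f)\ne\id$. This tuple has size $O(\delta_j)$ on $\Delta_{3/4}$ and degree at most $\exp(C4^j)$, where $C$ depends on $S$. For large $j$, Lemma \ref{effective} applies after rescaling $\Delta_{3/4}$ to $\Delta_1$. So almost every point of $I_{9/32}\supset I_{1/4}$ is a flow point, a contradiction.
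\end{proof}

\section{Examples and complements}

The convergence in Definition \ref{defflow} implies $C^\infty$ convergence on real points. Hence the flows in the closure of $G$ locally preserve every closed invariant set, and every measurable invariant set up to a null set. For conservative actions on surfaces this determines the dynamics almost everywhere.

\begin{corol}
In Theorem A, suppose that $M=K$ is a compact surface, that $s\in P\setminus Z$, and that $\rho_s(N)$ preserves a smooth area form. Then, up to a closed null set, $M$ is a countable disjoint union of invariant open sets on each of which $\rho_s(N)$ is minimal and ergodic.
\end{corol}

\begin{proof}
At a flow point, the fields $X,Y$ preserve the area form $\omega$. So the contraction of $\omega$ with $[X,Y]$ is, up to sign, the differential of the function $\omega(X,Y)$. Since $[X,Y]\ne0$, the fields are independent outside a proper analytic subset. Thus the open set $\Omega$ of points with two independent fields in the closure has full measure.

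Each point of $\Omega$ has a neighborhood $W$ whose points are joined to one another by these flows. Every orbit meeting $W$ is therefore dense in $W$. The indicator function of a measurable invariant set is killed by both fields in the sense of distributions, so it is almost everywhere constant on $W$. The saturations of the sets $W$ are thus minimal and ergodic, and any two of them are equal or disjoint.
\end{proof}

We now return to the setting of \cite{RR,Ri}.

\begin{corol}\label{germs}
Let $G$ be a non-solvable group of germs of $(\C^k,0)$ tangent to the identity. There are finitely many elements of $G$ and arbitrarily small neighborhoods $V\subset U$ of $0$ such that almost every point of $V$ is a flow point of the pseudogroup they generate on $U$. The same holds for all holomorphic maps sufficiently close to these elements on $U$, whether or not they fix a point.
\end{corol}

\begin{proof}
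Let $n=2k$, and choose a tuple $f$ in $G$ with $w_d(f)\ne\id$. The tuple $f_t(z)=f(tz)/t$ has size $O(t)$ on any fixed domain. The map $w_d(f_t)$ has size at least $ct^A$ on $\Delta_{1/2}$, where $A+1$ is the order of $w_d(f)-\id$ at $0$. So for small $t$ the inequalities of Theorem B hold strictly, and they persist under perturbation.
\end{proof}

The origin is not a flow point of a group tangent to the identity, so an exceptional set is unavoidable. Also, $N$ cannot be replaced by $\Gamma$ in Theorem A, as a constant family of Schottky groups shows.

\section{Almost perfect systems of vector fields}

In this section $Q$ is larger than a suitable absolute constant, $1/2\le r\le1$, and all implied constants are absolute.

\begin{defi}
A \emph{$Q$-system} on $\Delta_r$ is a finite family $X=(X_i)_{i\in I}$ of real vector fields, together with Lie polynomials $\Phi_i(X)=\sum_{a,b\in I}c_i^{ab}[X_a,X_b]$ of weight at most $Q$, such that
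$$\|X_i\|_r\le Q,\qquad\|X_i-\Phi_i(X)\|_r\le Q^{-20}\qquad(i\in I).$$
\end{defi}

We call $X_i-\Phi_i(X)$ the \emph{defects}. By (E1) we have:

\smallskip
\noindent($*$) If the norms and weights are $O(Q)$, then changing the fields by at most $t\le1$ changes the defects by $O(Q^3t)$, after a loss $1/Q$ of radius.

\smallskip
The next lemma is the key step. It replaces a system by a larger one made of brackets, and it gains enough accuracy to pay for ($*$).

\begin{lemma}\label{newton}
Let $(X_i)_{i\in I}$ be a $Q$-system on $\Delta_r$, and let $I'=I\sqcup I^2$. There are Lie polynomials $(P_i)_{i\in I'}$ of weight at most $Q^8$, whose monomials have degrees between $4$ and $8$, such that:
\begin{enumerate}
\item $\|P_i(X)-X_i\|_{r-1/Q}\le Q^{-16}$ for $i\in I$;
\item every family of real fields $(X'_i)_{i\in I'}$ with $\|X_i'-P_i(X)\|_{r-4/Q}\le Q^{-30}$ is a $10Q$-system on $\Delta_{r-5/Q}$.
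\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$U=\Phi(X),\qquad Y=\Phi(U),\qquad R=U-Y,\qquad W_{ab}=Q[Y_a,R_b].$$
The fields $P_i(X)$ are the $Y_i$ and the $W_{ab}$. In terms of $X$, the $Y_i$ have degree $4$ and weight at most $Q^3$. The $W_{ab}$ have degrees $6$ and $8$ and weight at most $2Q^7$.

Since $U=X+O(Q^{-20})$, property ($*$) gives $R=O(Q^{-17})$ on $\Delta_{r-1/Q}$. This proves (1). On $\Delta_{r-2/Q}$, (E1) gives $W_{ab}=O(Q^{-14})$ and $\Phi_i(R)=O(Q^{-32})$. Expanding $Y_i=\Phi_i(Y+R)$, we obtain
\begin{equation}\label{eqY}
Y_i=\Phi_i(Y)+Q^{-1}\sum_{a,b}c_i^{ab}(W_{ab}-W_{ba})+O(Q^{-32}).
\end{equation}
In particular $Y_a=\Phi_a(Y)+O(Q^{-14})$. Insert this in the definition of $W_{ab}$. On $\Delta_{r-3/Q}$ we get $W_{ab}=Q[\Phi_a(Y),R_b]+O(Q^{-29})$. By the Jacobi identity, this reads
\begin{equation}\label{eqW}
W_{ab}=\sum_{k,l}c_a^{kl}\big([Y_k,W_{lb}]-[Y_l,W_{kb}]\big)+O(Q^{-29}).
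\end{equation}

Now substitute (\ref{eqW}) in (\ref{eqY}). Every member of the family $(Y,W)$ is then a combination of brackets of two members, with weight at most $5Q$ and defect $O(Q^{-29})$. All the norms are at most $2Q$. By ($*$), a perturbation as in (2) has defects $O(Q^{-27})$. This is less than $(10Q)^{-20}$.
\end{proof}

A system on $\Delta_r$ is \emph{realized at scale $\delta>0$} in a pseudogroup $G$ if the maps $\id+\delta X_i$ on $\Delta_r$ are given by words in the generators of $G$.

\begin{lemma}\label{realize}
In Lemma \ref{newton}, suppose that $X$ has $p$ members and is realized at a scale $\delta\le(pQ)^{-100}$. Then some family $X'$ as in (2) is realized at scale $\delta^3$.
\end{lemma}

\begin{proof}
Let $\mu$ be a monomial of degree $q$, with $4\le q\le8$. By (E2), the map $\mu(\id+\zeta X)$ is defined and has size at most $1$ on $\Delta_{r-1/Q}$ for complex $|\zeta|\le cQ^{-2}$. By (E3) and Cauchy's inequalities in $\zeta$, we have $\mu(X)=O(Q^{16})$ and
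$$g_\mu:=\mu(\id+\delta X)=\id+\delta^q\mu(X)+O(Q^{18}\delta^{q+1}).$$

Write $P_i=\sum a_\mu\mu$; there are $O(p^8)$ terms. Let $k_\mu$ be $a_\mu\delta^{3-\deg\mu}$ rounded toward zero. Let $g$ be the product of the maps $g_\mu^{k_\mu}$, in any order. The sizes of all the factors $g_\mu^{\pm1}$ add up to $O(Q^{24}\delta^3)$. By (E2), on $\Delta_{r-2/Q}$,
$$g=\id+\delta^3P_i(X)+O\big(p^8Q^{16}\delta^4+Q^{26}\delta^4+Q^{49}\delta^6\big).$$
The three errors come from the rounding, the expansion of $g_\mu$, and the composition. Their sum is less than $\delta^3Q^{-30}$. Take $X_i'=(g-\id)/\delta^3$.
\end{proof}

\begin{prop}\label{flows}
Let $(X_i)_{i\in I}$ be a $Q$-system on $\Delta_{3/4}$ with $p$ members, realized in $G$ at a scale $\delta\le(pQ)^{-100}$. If $|X_i(0)|\ge Q^{-10}$ for some $i$, then $0$ is a flow point of $G$.
\end{prop}

\begin{proof}
Lemma \ref{realize} replaces $(p,Q,\delta)$ by $(p+p^2,10Q,\delta^3)$. Its hypothesis persists, because $10Q(p+p^2)\le(pQ)^3$. We can therefore iterate it, and the total loss of radius is less than $6/Q$.

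For $i\in I$ we obtain elements $\id+\delta_jX_i^{(j)}$ of $G$, where $\delta_j=\delta^{3^j}$ and
$$\|X_i^{(j+1)}-X_i^{(j)}\|_{1/2}\le2(10^jQ)^{-16}.$$
So $X_i^{(j)}$ converges on $\Delta_{1/2}$ to a field $X_i^\infty=X_i+O(Q^{-16})$. By the convergence of Euler's method, for small $\tau$ the maps $(\id+\delta_jX_i^{(j)})^{\lfloor\tau/\delta_j\rfloor}$ converge to $\exp(\tau X_i^\infty)$ on $\Delta_{1/4}$. Thus the fields $X_i^\infty$ are in the closure of $G$.

Finally, ($*$) gives $\Phi_i(X^\infty)(0)=X_i(0)+O(Q^{-13})$, which is non-zero for some $i$. Hence some bracket $[X_a^\infty,X_b^\infty]$ does not vanish at $0$.
\end{proof}

\section{Proof of Theorem \ref{pointwise}}

We work with sequences indexed by $\nu$, and omit the index. Fix a sequence $\delta\to0$ of positive numbers and a non-principal ultrafilter on the indices. Every statement about sequences is meant to hold on a set of indices belonging to the ultrafilter.

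A real sequence is \emph{moderate} if it is $O(\delta^{-A})$ for some $A$. It is \emph{negligible} if it is $O(\delta^A)$ for every $A$. The inverse of a non-negligible sequence is moderate. So moderate sequences modulo negligible ones form a field $\Bbbk$, Robinson's field of asymptotic numbers. Let $F$ be the free group, and $\ff$ the real free Lie algebra, on $2^d$ letters.

\subsection{Finding a system}

\begin{lemma}\label{seed}
Let $X$ be a sequence of tuples of real fields with $\|X_i\|_{1/2}\le1$, and let $a_0\in D^d\ff$. There is a finite set $\mathcal A\subset\ff$, consisting of $a_0$ and of monomials, with the following property. For every sufficiently large $B$, with $\eta=\delta^B$, the fields
$$Z_a(z)=a(X)(\eta z),\qquad a\in\mathcal A,$$
form an $\eta^{-2}$-system on $\Delta_1$.
\end{lemma}

\begin{proof}
The space of $40$-jets of vector fields at $0$ has dimension $d$. Let $V_j\subset\Bbbk^d$ be the $\Bbbk$-span of the jets of the fields $a(X)$ with $a\in D^j\ff$. These subspaces decrease, so $V_j=V_{j+1}$ for some $j\le d$.

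Let $\mathcal A\subset D^j\ff$ consist of $a_0$ and of finitely many monomials whose pairwise brackets have jets spanning $V_{j+1}$. For $a\in\mathcal A$ we can write
$$a(X)=\sum_{b,b'\in\mathcal A}c_a^{bb'}[b(X),b'(X)]+R_a,$$
where the coefficients are moderate and the $40$-jet of $R_a$ is negligible. Choose $A$ such that $\sum|c_a^{bb'}|$ and $\|R_a\|_{1/4}$ are at most $\delta^{-A}$. Then $\|R_a\|_\eta=O(\delta^{-A}\eta^{41})$.

Since $[Z_b,Z_{b'}](z)=\eta\,[b(X),b'(X)](\eta z)$, the fields $Z_a$ satisfy relations of weight at most $\delta^{-A}/\eta$, with defects $O(\delta^{-A}\eta^{41})$. For $B>A$, these are at most $\eta^{-2}$ and $\eta^{40}$ respectively. The norms of the $Z_a$ are bounded.
\end{proof}

More generally, for a monomial $\mu$ of degree $q$,
\begin{equation}\label{scaling}
\mu(Z_{a_1},Z_{a_2},\dots)(z)=\eta^{q-1}\mu(a_1,a_2,\dots)(X)(\eta z).
\end{equation}

\subsection{Realizing the system}

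Suppose that Theorem \ref{pointwise} fails for some $A$. Take a sequence of counterexamples $f$ with $\delta\to0$, generating pseudogroups $G$. By Lemma \ref{neish}, $f_i=\exp X_i$ on $\Delta_{1/2}$ up to a negligible error, with $\|X_i\|_{1/2}\le2\delta$.

For an integer $\ell$, let $\nn$ be the quotient of $\ff$ by the terms of degree greater than $\ell$. We identify it with the part of $\ff$ of degree at most $\ell$. The Campbell--Hausdorff product $*$ makes $\nn$ a nilpotent Lie group. There is a homomorphism $w\mapsto\bar w$ from $F$ to $\nn$ sending letters to letters. Put $\pi(a)=\exp a(X)$. For $a,b$ in a fixed compact subset of $\nn$ and for a fixed word $w$, we have on $\Delta_{1/4}$
\begin{equation}\label{bch}
\pi(a)\circ\pi(b)=\pi(a*b)+O(\delta^{\ell+1}),\qquad w(f)=\pi(\bar w)+O(\delta^{\ell+1}).
\end{equation}
To see the first estimate, replace $X$ by $\zeta X$. The two sides agree to order $\ell$ in $\zeta$ and are bounded for $|\zeta|\le c/\delta$, so Schwarz's lemma applies. The second estimate follows from the first.

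First take $\ell\ge A$ and $a_0=\overline{w_d}$. This element lies in $D^d\ff$. By (\ref{bch}), $|\pi(a_0)(0)|\ge\delta^A/2$. The Lipschitz constant of $a_0(X)$ tends to $0$, so $|a_0(X)(0)|\ge\delta^A/4$.

Apply Lemma \ref{seed} with some large $B>A$, and put
$$Q=\eta^{-2},\qquad\tau=Q^{-101}.$$
Fix $j\geq1$ such that $q=4^j\ge405B$. Then $\delta^q\le\eta\tau^2$.

Apply Lemma \ref{newton} $j$ times, with no perturbation. We get a $10^jQ$-system $(Z_b')$ on $\Delta_{0.9}$ whose number $p$ of members does not depend on $\nu$. It satisfies $Z'_{a_0}=Z_{a_0}+O(Q^{-16})$. By (\ref{scaling}),
$$Z_b'(z)=P_b(X)(\eta z),$$
where the $P_b\in\ff$ have bounded degrees, moderate coefficients, and no term of degree less than $q$.

Fix $b$ and put $T=\tau\eta P_b$. In the coordinate $z=x/\eta$, the field $T(X)$ becomes $\tau Z_b'$. So on $\Delta_{0.85\eta}$ it has norm $o(\eta)$ and Lipschitz constant $o(1)$. The coefficients of $T$ may nevertheless be very large, so we follow its flow in many short steps.

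\smallskip
\noindent{\it Claim. Some $g\in G$, defined on $\Delta_{0.8\eta}$, satisfies $g=\exp T(X)+O(\delta^q)$ there.}

\smallskip
Choose $A_1$ such that $T/J$ has bounded coefficients, where $J=\lceil\delta^{-A_1}\rceil$. Now take a new value $\ell\ge\max(\deg T,A_1+q)$. Let $\nn_q\subset\nn$ be the ideal spanned by the monomials of degree at least $q$; it is a term of the lower central series. By Malcev's theory \cite[Chapter II]{Ra}, the image $\Lambda$ of $F$ is a lattice in $\nn$, and $\Lambda\cap\nn_q$ is cocompact in $\nn_q$. Hence we can write
$$kT/J=u_k*\gamma_k\qquad(0\le k\le J),$$
where $\gamma_k\in\Lambda$, the $u_k$ lie in a fixed compact subset of $\nn_q$, and $u_0=\gamma_0=0$. In particular $\pi(u_k)=\id+O(\delta^q)$.

The elements
$$\gamma_{k+1}*\gamma_k^{-1}=u_{k+1}^{-1}*(T/J)*u_k$$
belong to a bounded, and so finite, subset of $\Lambda$. Represent them by words $v_k$ from a fixed finite list. Given $x_0\in\Delta_{0.8\eta}$, put $x_{k+1}=v_k(f)(x_k)$ and $y_k=\pi(u_k)(x_k)$. As long as these points stay in $\Delta_\eta$, (\ref{bch}) gives, uniformly in $k$,
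$$y_{k+1}=\exp(T(X)/J)(y_k)+O(\delta^{\ell+1}).$$
On $\Delta_{0.84\eta}$, the map $\exp(T(X)/J)$ has Lipschitz constant at most $e^{1/J}$. By induction on $k$, the point $y_k$ is within $O(J\delta^{\ell+1})=O(\delta^q)$ of $\exp(kT(X)/J)(x_0)$. In particular it stays in $\Delta_{0.84\eta}$. So $g=v_{J-1}(f)\circ\dots\circ v_0(f)$ proves the claim.

\smallskip
In the coordinate $z$, on $\Delta_{0.8}$, the claim reads
$$g=\exp(\tau Z_b')+O(\tau^2)=\id+\tau Z_b'',\qquad Z_b''=Z_b'+O(Q^{-99}).$$
Use part (2) of Lemma \ref{newton} in the last of its $j$ applications, with $r=0.8$. It shows that $(Z''_b)$ is a $10^jQ$-system on $\Delta_{3/4}$. This system is realized at scale $\tau\le(p\,10^jQ)^{-100}$, and $|Z''_{a_0}(0)|\ge\delta^A/8\ge Q^{-10}$. By Proposition \ref{flows}, $0$ is a flow point of $G$. This contradiction proves Theorem \ref{pointwise}.\qed

\section{Proof of Theorem \ref{renorm}}

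In this section $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line.

\subsection{A lower bound for iterated brackets}

Let $M_0$ be the set of monomials of degree at most $\ell_0$ in $2^d$ letters. Let $M_{j+1}$ be obtained by substituting elements of $M_j$ in the monomials of degree between $4$ and $8$.

\begin{lemma}\label{lower}
For a suitable $\ell_0=\ell_0(n)$ the following holds. Let $Y$ be a tuple of real fields with $\|Y_i\|_{1/2}\le1$ and $|w_d(Y)(0)|\ge\sigma$, where $0<\sigma\le c$. Then for every $j$, some $\mu\in M_j$ satisfies $|\mu(Y)(0)|\ge\sigma^{C8^j}$.
\end{lemma}

\begin{proof}
We first claim that, for some $\ell_0$ and all such data with $\sigma\le1/\ell_0$, there are $B\in[1,\ell_0]$ and $\mathcal A\subset M_0$, containing $w_d$, for which the fields $Z_a(z)=a(Y)(\sigma^Bz)$ form a $Q$-system on $\Delta_1$ with $Q=\sigma^{-2B}$. Otherwise, take a counterexample for each $\ell_0=\nu$. This sequence contradicts Lemma \ref{seed}, applied with $\delta=\sigma$ and with $a_0$ the monomial $w_d$.

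Apply Lemma \ref{newton} $j$ times, with no perturbation. The member indexed by $w_d$ changes by $O(Q^{-16})$, so its value at $0$ has norm at least $\sigma/2$. It is a Lie polynomial in $Z$ of weight at most $H_j$, where $H_0=1$ and $H_{i+1}=(10^iQ)^8H_i^8$. Thus $H_j\le Q^{C8^j}$. One of its monomials has norm at least $\sigma/(2H_j)$ at $0$. By (\ref{scaling}), the same lower bound holds for the corresponding element of $M_j$ evaluated on $Y$.
\end{proof}

\subsection{From brackets to commutators}

Let $f$ be as in Theorem \ref{renorm}. Put $L=\delta^{-\kappa}$ and $\sigma=e^{-L}$. Let $j$ be the largest multiple of $d$ with $2^j\le L^2$.

Lemma \ref{neish} gives real fields $X_i$ with $\|X_i\|_{0.85}\le2\delta$. In any word of length at most $\delta^{-1/2}$, replacing $f_i$ by $\exp X_i$ changes the result on $\Delta_{0.8}$ by at most $e^{-c/\delta}$. Indeed, each factor has Lipschitz constant $1+O(\delta)$.

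\smallskip
\noindent{\it Step 1: a bracket that is not too small.} Call a field \emph{basic} if it has the form $\Ad(h)X_i=h_*X_i$, where $h$ is a product of a bounded number of maps $\exp(sX_k)$ with $s\in[-1,1]$.

The velocity of a path of maps $g_t$ is $\xi_t=\dot g_t\circ g_t^{-1}$. If $g_0=\id$, then for every field $V$,
\begin{equation}\label{ad}
(\Ad(g_t)-1)V=\int_0^t[\xi_s,\Ad(g_s)V]\,ds.
\end{equation}
If paths $a_t,b_t$ have velocities $\alpha_t,\beta_t$, then $[a_t,b_t]$ has velocity
$$\big(1-\Ad(a_tb_ta_t^{-1})\big)\alpha_t+\Ad(a_t)\big(1-\Ad(b_ta_t^{-1}b_t^{-1})\big)\beta_t.$$
Apply (\ref{ad}) to the paths $s\mapsto a_tb_sa_t^{-1}$ and $s\mapsto b_ta_s^{-1}b_t^{-1}$. By induction on $k\le d$, the velocity of $t\mapsto w_k(\exp tX_{i_1},\exp tX_{i_2},\dots)$, for $0\le t\le1$, is an integral of fields $w_k(Y)$ with basic entries, against a signed measure of bounded total variation.

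The map $w_d(\exp X)$ has size at least $\sigma/2$ on $\Delta_{1/2}$. Hence some tuple $Y$ of basic fields satisfies $\|w_d(Y)\|_{0.6}\ge c\sigma$. These fields are $O(\delta)$ on $\Delta_{0.8}$. By (E4), $|w_d(Y)(x)|\ge\sigma^C$ at some $x\in I_{1/2}$. Apply Lemma \ref{lower} to the fields $z\mapsto Y_i(x+z/2)$. We find $\mu\in M_j$ such that
$$|\mu(Y)(x)|\ge e^{-N},\qquad N=\lceil C8^jL\rceil=O(L^7).$$

\smallskip
\noindent{\it Step 2: integer times.} A monomial of degree at most $8$ is a group word of length at most $2^9$. So the elements of $M_i$, for $i\le j$, have length $O(2^{9j})=O(L^{18})$.

Write $Y_i=\Ad(h_i(s^0))X_{k_i}$, where $s^0$ collects the boundedly many times occurring in the maps $h_i$. Put
$$b_i(s,t)=h_i(s)\circ\exp(tX_{k_i})\circ h_i(s)^{-1},\qquad\varphi(s,t)=\mu(b(s,t))(x)-x.$$
By (E2), $\varphi$ is holomorphic and bounded by $1$ on the polydisc of radius $\delta^{-1/2}$. By (E3), $\mu(Y)(x)$ is a Taylor coefficient of $t\mapsto\varphi(s^0,t)$. So $|\varphi|\ge e^{-N}$ somewhere on the closed unit polydisc.

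On the closed polydisc of radius $N$, the map $\varphi$ differs from its Taylor polynomial of degree $N$ by at most $2(N\delta^{1/2})^{N+1}\le\delta^{N/4}$. By Lagrange interpolation in each variable, this polynomial is bounded on the unit polydisc by $C^N$ times its maximum over the points with coordinates in $\{0,\dots,N\}$. Therefore $|\varphi|\ge e^{-CN}$ at one of these points.

At that point the $b_i$ are words of length $O(N)$ in the maps $\exp X_k$. From now on, let $b$ denote the same words in $f$. For $i\le j$, the elements of $M_i(b)$ are words in $f$ of length $O(L^{25})\le\delta^{-1/8}$. Since $e^{-c/\delta}$ is much smaller than $e^{-CN}$, we have
\begin{equation}\label{final}
\|\mu(b)-\id\|_{1/2}\ge\exp(-C8^jL).
\end{equation}

We also need an upper bound. Replace $f$ by $\id+\zeta(f-\id)$, with $|\zeta|\le\delta^{-1/2}$. By (E2), the elements of $M_i(b)$ are defined and have size at most $1$ on $\Delta_{r-\lambda/4}$. By (E3), they equal $\id+O(\zeta^{4^i})$. Schwarz's lemma, at $\zeta=1$, shows that $M_i(b)$ has size at most $\delta^3$ on $\Delta_{r-\lambda/4}$ for $2\le i\le j$.

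\smallskip
\noindent{\it Step 3: the new tuple.} Let $\theta_i$ be the size of $M_i(b)$ on $\Delta_{0.7}$. By (\ref{final}), all the $\theta_i$ with $i\le j$ are positive. Suppose that $\theta_{i+d}<\theta_i^{16^d}$ for $i=d,2d,\dots,j-d$. Then $\theta_j\le\exp(-16^{j-d})$. Since $2^j\ge2^{-d}L^2$, this contradicts (\ref{final}) when $\delta$ is small. So there is $i\ge d$ with $i+d\leq j$ and
$$\theta_{i+d}\ge\theta_i^{16^d}.$$

The elements of $M_{i+d}(b)$ are values on $M_i(b)$ of a fixed finite list of words in a $d$-th derived group. By (E4), one of them has size at least $\theta_i^C$ on $\Delta_{0.4}$. By (E5), there is a tuple $f'$ of words of bounded length in $M_i(b)$ such that
$$\|w_d(f')-\id\|_{1/2}\ge\theta_i^C.$$
The entries of $f'$ are products of commutators of words in $f$. Its size $\theta'$ on $\Delta_{2/3}$ satisfies $0<\theta'\le C\theta_i$. Hence $\|w_d(f')-\id\|_{1/2}\ge(\theta')^A$ for some $A=A(n)$.

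Finally, $f'$ has size at most $C\delta^3\le\delta^2$ on $\Delta_{r-\lambda/2}$. Hadamard's three circles theorem, for the radii $2/3$, $r-\lambda$ and $r-\lambda/2$, gives $\delta'\le(\theta')^{c\lambda}$. Since $1/\lambda\le\log(1/\delta')$, we conclude that
$$A\log(1/\theta')\le C\log^2(1/\delta')\le(\delta')^{-\kappa}.$$
This proves Theorem \ref{renorm}, and with it Theorems A, B and C.\qed

\end{document}
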